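\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\Var{\mathsf{Var}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newtheorem{defi}{Definition}[section]
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{theo}[defi]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{A displacement inequality and its application to First Passage Percolation with arbitrary edge times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the effect of moving the starting point on the passage time to a half-space of $\ZZ^d$. From this we derive, in every dimension and every direction, a bound on the fluctuations of First Passage Percolation in terms of the limit shape alone. The variance at distance $n$ is at most $n^{2/3}$, up to a power of $\log n$, as soon as \emph{one} planar section of the limit shape is curved in the direction of travel. Without any assumption on the shape, such directions are dense off its facets and form a set of dimension at least $d-2$. The edge times may have atoms or heavy tails, and may be infinite, so the graph distance in supercritical percolation is covered. For finite edge times, the only moment condition is the one needed for the variance to be finite.

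\medskip\noindent{\bf Résumé}: Une inégalité de déplacement pour les temps d'atteinte d'un demi-espace permet de majorer la variance en percolation de premier passage par $n^{2/3}$, à un facteur logarithmique près, dès qu'une section plane de la forme limite est courbée. La dimension est quelconque et les temps d'arêtes peuvent être infinis.
\end{abstract}

\noindent{\small AMS classification: Primary 60K35; secondary 60E15.\\
Keywords: First Passage Percolation, chemical distance, competing growth, limit shape.}

\section{Introduction}

Hammersley and Welsh \cite{HW} proposed First Passage Percolation as a description of a liquid seeping through a disordered solid; the book \cite{ADH} surveys the subject. Let $d\geq2$, and give the edges $e$ of $\ZZ^d$ independent times $\omega_e$ with a common law $\nu$ on $[0,\infty]$. With $p_c$ the bond percolation threshold, we assume throughout that
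\begin{equation}\label{hyp}
\nu(\{0\})<p_c<\nu([0,\infty))\;.
\end{equation}
The passage time $T(x,y)$ is the infimum of $\sum_{e\in\gamma}\omega_e$ over the paths $\gamma$ from $x$ to $y$, and $f_v=T(0,v)$. Since $f_v$ may be infinite, we also use the customary regularization. Fix a large number $b$, let $\cC$ be the infinite cluster of edges with $\omega_e\leq b$, and let $x^*$ be the vertex of $\cC$ nearest to $x$, ties being broken in a translation invariant way. Put $f_v^*=T(0^*,v^*)$. There is a norm $\mu$ on $\RR^d$, the time constant, such that $\EE f^*_v\geq\mu(v)$ and $f_v^*/\mu(v)\to1$ in probability as $|v|\to\infty$ (see \cite{Kesten86,CT}). Its unit ball $\cB$ is the limit shape.

The variance of $f_v$ is predicted to be of order $|v|^{2/3}$ in the plane, and smaller in higher dimensions. Kesten \cite{Kesten93} bounded it by $O(|v|)$. Benjamini, Kalai and Schramm \cite{BKS} obtained $O(|v|/\log|v|)$ for two-valued times, and Benaïm and Rossignol \cite{BR} did so for their class of nearly gamma laws. Damron, Hanson and Sosoe \cite{DHS} reduced the moment hypothesis to $\EE\,\omega_e^2\log_+\omega_e<\infty$, with no regularity, and Dembin \cite{Dembin} treated the graph distance in supercritical percolation. Bounds of order $|v|^{1-\eps}$, with an unspecified $\eps$, were proved for rotationally invariant models by Basu, Sidoravicius and Sly \cite{BSS} and by Armstrong and Bou-Rabee \cite{AB}. The latter also report such a bound on the lattice, in directions where $\mu$ satisfies a nondegenerate $C^{2,\alpha}$ condition. In the plane, preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang report convergence to the directed landscape under specific assumptions on the weights. We know these only through the account in \cite{KPZEW}, and make no claim of priority where they apply. Our main interest is in $d\geq3$.

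Our main result is Theorem \ref{main}. It bounds $\|f_v^*-\mu(v)\|_2$, for every $v$ and every law satisfying (\ref{hyp}), by an explicit quantity read off the limit shape. In particular,
\begin{equation}\label{goal}
\Var(f_v^*)=O\big(|v|^{2/3}\log^{C}|v|\big)
\end{equation}
along every direction in which at least one two-dimensional section of $\cB$ is curved. Nothing is required in the other $d-2$ tangent directions. This makes the result unconditional on a large set: every arc of a section of $\partial\cB$, other than a straight segment, contains a direction where (\ref{goal}) holds. When the edge times are finite, $f_v^*$ may be replaced by $f_v$ provided that $\EE Y^2<\infty$, where $Y$ is the minimum of $2d$ independent edge times. This condition is necessary, since $f_v$ is at least the smallest time of an edge at the origin.

One would like to have (\ref{goal}) in all directions, and a smaller exponent when $d\geq3$. We prove neither. In a direction where all the sections of $\cB$ are flat, our bound does not improve on Kesten's. The theorem reduces the first question to a geometric property of $\cB$, weaker than Newman's uniform curvature hypothesis \cite{Newman}.

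As in \cite{BKS}, we compare a passage time with its translates. There, a translation by $z$ is charged $O(|z|)$. We show that for passage times to a half-space it costs only about $|z|^{1/2}$, so that one can afford to reach independent copies. The proof lets two infections compete, as in H\"aggstr\"om and Pemantle \cite{HP}, and translates the territory of one of them. It is in the spirit of the comparison between more and less spread out initial sets for the contact process \cite[Chapter VI]{Liggett}. Confining geodesics by means of curvature is an idea of Newman and Piza \cite{NP}. To pass from half-spaces to points, we steer a path with the log-Laplace transform of a convex body, the function behind the entropic barrier of Bubeck and Eldan \cite{BE}.

Section \ref{sec:disp} contains the displacement inequality. In Section \ref{sec:ext} it is turned into a comparison between passage times and the time constant. Section \ref{sec:app} deals with $f_v^*$ and $f_v$.

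\paragraph{Notation}
We write $|\cdot|$ for the Euclidean norm and $\Lambda(N)=[-N,N]^d\cap\ZZ^d$. Positive constants $c,C$ depend only on $d$, $\nu$, $b$ and, when one is fixed, a direction. Let
$$K=\{q\in\RR^d:\ q\cdot y\leq\mu(y)\text{ for all }y\}$$
be the unit ball of the norm $\|\cdot\|_*$ dual to $\mu$. For each $y$, fix $p_y\in K$ with $p_y\cdot y=\mu(y)$. For $q\in K$, set
$$g_q(y)=\mu(y)-q\cdot y\geq0\;,\qquad\lambda(q)=\max\{|\zeta|:\ q+\zeta\in K,\ q-\zeta\in K\}\;.$$

Throughout, $n$ is a large integer and $r=\lceil\log^2n\rceil$. We denote by $T_n$ the passage time for the truncated edge times $\tau_e=\min(\omega_e,r^2)$, so that $T_n(x,y)\leq r^2\|x-y\|_1$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(n^{-k})$ for every $k$, uniformly in the deterministic parameters. Polynomially many such events hold simultaneously w.o.p. The powers of $n$ and $r$ below are not optimized.

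By Kesten \cite[Proposition 5.8]{Kesten86}, applied to $\min(\omega_e,1)$, there is $a>0$ such that
\begin{equation}\label{kesten}
\PP\big(\text{some self-avoiding path from $0$ with at least $m$ edges has $\tau$-time}<am\big)\leq Ce^{-cm}.
\end{equation}
We use this without further mention to keep geodesics inside boxes.

\section{A displacement inequality for passage times to half-spaces}\label{sec:disp}

For $q\in\RR^d\setminus\{0\}$ and $0<\ell\leq n^7|q|$, let
$$\cH_x=\{u\in\ZZ^d:\ q\cdot(u-x)\geq\ell\}\;,\qquad h(x)=h_{q,\ell}(x)=T_n(x,\cH_x)\;.$$
The field $h$ is stationary, and $0\leq h\leq n^8$. We first move one of two starting points by a single step, and then iterate.

\subsection*{\emph{The case of a single step}}

\begin{prop}\label{step}
Let $x,y\in\Lambda(2n^{20})$ satisfy $|q\cdot(x-y)|\leq2d|q|$, and let $z\in\ZZ^d$ be a unit vector. For every real $s$,
$$\EE\min\big(h(x),h(y+z)+s\big)\leq\EE\min\big(h(x),h(y)+s\big)+r^6\,\PP\big(|h(x)-h(y)-s|\leq r^6\big)+e^{-r^2}.$$
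\end{prop}

\begin{rem}
The triangle inequality would give an error of order $r^2$. The point is that an error is incurred only when the two terms of the minimum are nearly tied.
\end{rem}

\begin{proof}
By stationarity, the left-hand side equals $s+\EE\min(h(y),h(x-z)-s)$. Exchanging $x$ and $y$ if necessary, we may thus assume that $s\geq0$.

\emph{The exploration.} Run Dijkstra's algorithm for the times $\tau$, with a red source $x$ starting at time $0$ and a blue source $y$ starting at time $s$. It settles the vertices one at a time, beginning with $x$, in nondecreasing order of
$$t(u)=\min\big(T_n(x,u),\,s+T_n(y,u)\big)\;.$$
Ties are broken by a fixed rule, and we stop when $t$ exceeds $n^8$. A settled vertex $u$ is either a source settled at its starting time, or has a parent: an earlier neighbour through which $t(u)$ is attained, and whose colour $u$ inherits. The \emph{branch} of $u$ is its line of ancestors, from the source to $u$. Just after settling a vertex, the algorithm reads the times of the incident edges not read so far, and we say that the vertex \emph{owns} these edges. The edge between a vertex and its parent is owned by the parent.

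Call a blue vertex \emph{blocked} if some red vertex settled before it lies within $\ell^1$-distance $r^3$ of it, and \emph{free} otherwise.

\emph{A second environment.} We build $\tau'$ during the exploration. When an edge $e$ is read, we set $\tau'_e=\tau_e$ if its owner is red, and $\tau'_{e+z}=\tau_e$ if its owner is blue and free. If the coordinate of $\tau'$ in question already has a value, we leave it unchanged and say that a \emph{conflict} occurs. Coordinates which never receive a value are sampled independently, with the law of $\tau_e$. The destination of each time is decided before that time is read, and no coordinate is written twice. Hence $\tau'$ has the same law as $\tau$. We use primes for the quantities computed from $\tau'$.

Let $G$ be the event that every self-avoiding path starting in $\Lambda(n^{21})$ with $m\geq r^3/2$ edges has $\tau$-time at least $am$. By (\ref{kesten}), $n^8\PP(G^c)\leq e^{-r^2}$. On $G$, the settled vertices lie in $\Lambda(n^{21})$, and we claim that there is no conflict. A conflict requires a red vertex $u$ and a free blue vertex $w$ with $\|u-w\|_1\leq2$. Then $u$ is settled after $w$, and $t(u)\leq t(w)+2r^2$. Let $u'$ be the first vertex on the branch of $u$ to be settled after $w$. It is not $x$. Its parent is red and is settled before $w$, so it is at distance more than $r^3$ from $w$. The part of the branch from $u'$ to $u$ therefore has at least $r^3-3$ edges, while its time is $t(u)-t(u')\leq2r^2$. This is impossible on $G$.

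\emph{Comparison.} On $G$, a settled vertex $u$ falls into one of three cases.
\begin{itemize}
\item[(A)] $u$ is red. Its branch is copied in place, so $T_n'(x,u)\leq t(u)=T_n(x,u)$.
\item[(B)] $u$ is blue and its branch has no blocked vertex. The branch is copied with a shift, so $s+T_n'(y+z,u+z)\leq t(u)$.
\item[(C)] $u$ is blue and its branch has a last blocked vertex $w$. There is a red vertex $w'$ with $t(w')\leq t(w)$ and $\|w-w'\|_1\leq r^3$. Follow the branch of $w'$, move to $w$, and follow the blue branch to $u$. This gives $T_n(x,u)\leq t(u)+r^5$. All edges of the blue branch beyond $w$, except the first, are copied with a shift. The corresponding route in $\tau'$ gives $T_n'(x,u+z)\leq t(u)+r^5+2r^2$.
\end{itemize}
Let $M=\min(h(x),h(y)+s)$ and $M'=\min(h'(x),h'(y+z)+s)$. Let $u$ be the endpoint of a path realizing $M$, so that $t(u)\leq M$. By the hypothesis on $x-y$, both $u$ and $u+z$ are within distance $C$ of each of $\cH_x$, $\cH_y$ and $\cH_{y+z}$. In all three cases, $M'\leq M+r^6$.

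If $h(x)<h(y)+s-r^6$, then $u\in\cH_x$. Moreover $u$ is red, since otherwise $h(y)+s\leq M+Cr^2$. By (A), $M'\leq M$. If $h(y)+s<h(x)-r^6$, then $u+z\in\cH_{y+z}$. Cases (A) and (C) would give $h(x)\leq M+r^5+Cr^2$, so (B) holds, and again $M'\leq M$. Finally, $M'-M\leq n^8$ off $G$. Taking expectations ends the proof.
\end{proof}

\subsection*{\emph{The case of distant points}}

\begin{coro}\label{diffusive}
If $x,y\in\Lambda(n^{20})$ and $|q\cdot(x-y)|\leq d|q|$, then w.o.p.
$$|h(x)-h(y)|\leq r^8|x-y|^{1/2}\;.$$
\end{coro}

\begin{proof}
Choose a lattice path $x=y_0,\dots,y_J=y$, with $J=\|x-y\|_1$, which stays within distance $d$ of the segment $[x,y]$. The variables $B_j=h(x)-h(y_j)$ are centred, and $\min(h(x),h(y_j)+s)=h(x)-(B_j-s)_+$. Proposition \ref{step}, applied to $y_j$ and $z=y_{j-1}-y_j$, gives
$$\EE(B_j-s)_+-\EE(B_{j-1}-s)_+\leq r^6\,\PP(|B_j-s|\leq r^6)+e^{-r^2}\;.$$
The left-hand side vanishes for $|s|>n^8$. We integrate over $|s|\leq n^8$ against the second derivative of $s^{2r}$, and get
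$$\EE B_j^{2r}-\EE B_{j-1}^{2r}\leq8r^{14}\,\EE(|B_j|+r^6)^{2r-2}+1\;.$$
Thus $A=\max_j\|B_j\|_{2r}$ satisfies $A^{2r}\leq J\big(8r^{14}(A+r^6)^{2r-2}+1\big)$. If $A\geq2r^7$, then $(A+r^6)^{2r-2}\leq eA^{2r-2}$. In any case, $A\leq5r^7\sqrt J$. By Markov's inequality, $|B_J|$ exceeds $5er^7\sqrt J$ with probability at most $e^{-2r}$.
\end{proof}

\section{Extension to deviations from the time constant}\label{sec:ext}

We now show that the half-space with normal $q$ is reached at the time predicted by $\mu$, with an error governed by $1/\lambda(q)$.

\begin{prop}\label{half}
Suppose that $1/4\leq\|q\|_*\leq1-n^{-2}$ and $r^{20}/\lambda(q)\leq S\leq n$. Then w.o.p., for all $x,y\in\Lambda(n^{18})$:
\begin{description}
\item[(a)] $T_n(x,y)\geq q\cdot(y-x)-S$;
\item[(b)] $h_{q,\ell}(x)\leq\ell+S$ for every integer $1\leq\ell\leq n^2$ such that $\ell/\|q\|_*\leq\ell+S/2$.
\end{description}
\end{prop}

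The proof starts from rough bounds and halves the error repeatedly. The rough bounds use two standard percolation estimates, valid when $b$ is large enough.
\begin{description}
\item[(P1)] With probability at least $1-Ce^{-cm}$, we have $|0^*|\leq m$, and every path from $0$ with diameter at least $m$ and finite edge times meets $\cC$.
\item[(P2)] If $m\geq|x-y|$, then $\PP(x,y\in\cC,\ T(x,y)>Cm)\leq Ce^{-cm}$.
\end{description}
To see (P1), choose a box size for which, with probability close to $1$, the finite edges form a crossing cluster in the box and no other large cluster \cite[Theorem 7.61]{Grimmett}. Then choose $b$ so that, with probability close to $1$, none of these edges has a time above $b$. Overlapping boxes with both properties form a highly supercritical, finitely dependent percolation. By Peierls' argument, the holes of its infinite cluster have exponential tails, and a long path of finite edges which reaches this cluster meets $\cC$. Estimate (P2) is the theorem of Antal and Pisztora \cite{AP}; when $m$ is much larger than $|x-y|$, one applies it twice, through a point of $\cC$ at distance of order $m$. In particular, $\|f_v^*\|_4\leq C|v|$.

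The next lemma combines known methods: truncation as in Zhang \cite{Zhang}, Talagrand's inequality, and a skeleton argument as in Alexander \cite{Alexander}. We give a proof because no moment is assumed here.

\begin{lemm}\label{rough}
\begin{description}
\item[(i)] W.o.p., $|T_n(x,y)-T(x^*,y^*)|\leq r^4$ for all $x,y\in\Lambda(n^{20})$.
\item[(ii)] W.o.p., $T_n(x,y)\geq\mu(y-x)-r^3|y-x|^{1/2}$ for all $x,y\in\Lambda(n^{19})$ with $|y-x|\geq n$.
\item[(iii)] Let $N=n^{15}$ and $p\in\partial K$. There is $y\in\ZZ^d$ with $\|y\|_\infty=N$ such that w.o.p.\ $T_n(0,y)\leq p\cdot y+r^3\sqrt N$.
\end{description}
\end{lemm}

\begin{proof}
W.o.p., the properties in (P1) hold with $m=r$ around every vertex of $\Lambda(n^{21})$, and $T(x,y)\leq C(|x-y|+r)$ for all $x,y\in\cC$ in this box. Cut a $T_n$-geodesic from $x^*$ to $y^*$ at its visits to $\cC$. A piece whose endpoints are at distance $m$ has $\tau$-time at most $C(m+r)$. If $m\geq10r$, it contains at least $m/(10r)$ infinite edges, which cost at least $mr/10$; this is a contradiction. So each piece costs less than $r^2$ and contains no truncated edge. Hence $T_n(x^*,y^*)=T(x^*,y^*)$. Since $T_n(x,x^*)\leq Cr^3$, this proves (i).

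Let $y\in\Lambda(n^{20})$, $|y|\geq n$, and $N=\|y\|_\infty$. Let $U_y$ be the least $\tau$-time of a self-avoiding path from $0$ to $y$ with at most $C_1N$ edges, and let $M_y$ be a median of $U_y$. If the constant $C_1$ is large, then $U_y=T_n(0,y)$ w.o.p., by (i), (P2) and (\ref{kesten}). Now $U_y$ is a concave, $\sqrt{C_1N}$-Lipschitz function of independent variables in $[0,r^2]$. Talagrand's inequality \cite{Talagrand} for such functions reads
\begin{equation}\label{tal}
\PP(|U_y-M_y|\geq t)\leq4\exp\big(-t^2/(4C_1r^4N)\big)\;.
\end{equation}
So $|T_n(0,y)-M_y|\leq r^3\sqrt N/3$ w.o.p. By (i), $\mu(y)\leq\EE f_y^*\leq M_y+r^3\sqrt N/3+2r^4$, and (ii) follows by stationarity.

For (iii), put $\theta=1/(r^2\sqrt N)$ and
$$\Gamma(y)=\EE\exp\big(\theta(p\cdot y-T(0,y))\big)\;,\qquad\rho=\sum_{\|y\|_\infty=N}\Gamma(y)\;.$$
A self-avoiding path from $0$ to $w$ splits into $k\geq\|w\|_\infty/N-1$ edge-disjoint pieces whose displacements have sup norm $N$, and a last piece with a smaller displacement. By the van den Berg--Kesten inequality for passage times \cite[Theorem 4.8]{Kesten86}, the least total time of disjoint paths with given endpoints stochastically dominates the sum of independent copies of the corresponding passage times. Summing over the endpoints,
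$$\Gamma(w)\leq e^{C\theta N}\sum_{k\geq\|w\|_\infty/N-1}\rho^k\;.$$
Keep $n$ fixed, and let $w\to\infty$ with $g_p(w)$ bounded. Since $\PP(0,w\in\cC)\geq c$, we have $\Gamma(w)\geq e^{-o(|w|)}$. Hence $\rho\geq1$, and some $y$ with $\|y\|_\infty=N$ has $\Gamma(y)\geq N^{-d}$. On the other hand, by (\ref{tal}) and (\ref{kesten}),
$$\EE e^{-\theta T(0,y)}\leq Ce^{-\theta M_y}+e^{-\theta aC_1N}+Ce^{-cN}\;.$$
For large $C_1$, this gives $\Gamma(y)\leq Ce^{\theta(p\cdot y-M_y)}+e^{-\theta N}$. Thus $M_y\leq p\cdot y+Cr^2\sqrt N\log N$, which proves (iii).
\end{proof}

The displacement inequality enters through the following lemma: if a half-space is reached quickly from one point, then its translates are reached quickly from all points.

\begin{lemm}\label{transfer}
Let $c\leq|q|\leq C$ and $|\zeta|\leq C$. Let $\delta\geq n^{-3}$ be the length of the component of $\zeta$ orthogonal to $q$, and let $r^{18}/\delta\leq S\leq2n^6$. W.o.p., the following holds for all $x\in\Lambda(n^{19})$ and all integers $1\leq\ell\leq n^6$. If $h_{q,\ell}(x)\leq\ell+S$ and
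\begin{equation}\label{conf}
T_n(y,y')\geq q\cdot(y'-y)+|\zeta\cdot(y'-y)|-S\qquad\text{for all }y,y'\in x+\Lambda(n^{11})\;,
\end{equation}
then $h_{q,\ell}(x')\leq h_{q,\ell}(x)+S/8$ for all $x'\in\Lambda(n^{19})$.
\end{lemm}

\begin{proof}
It is enough to treat a fixed $\ell$. Let $\tilde h(x)\in[h(x),\infty]$ be defined like $h(x)$, using only paths in the slab $\{y:|\zeta\cdot(y-x)|\leq4S\}$, and let $M$ be a median of $\tilde h(0)$. Let $\xi$ be the unit vector along the component of $\zeta$ orthogonal to $q$. For $1\leq j\leq r$, let $z_j$ be a lattice point nearest to $9jS\delta^{-1}\xi$, so that $|z_j|\leq n^{10}$.

The slabs around the points $x+z_j$ are disjoint, so the variables $\tilde h(x+z_j)$ are independent. Therefore, w.o.p., for every $x\in\Lambda(n^{19})$,
\begin{equation}\label{straddle}
\min_j\tilde h(x+z_j)\leq M\leq\max_j\tilde h(x+z_j)\;.
\end{equation}
By Corollary \ref{diffusive}, w.o.p., for all such $x$ and all $j$,
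\begin{equation}\label{close}
|h(x+z_j)-h(x)|\leq r^8(CrS/\delta)^{1/2}\leq S/16\;.
\end{equation}
Now let $x$ satisfy the hypotheses, and let $y$ be a vertex of a path realizing $h(x+z_j)$. Applying (\ref{conf}) before and after $y$ gives
$$\ell+2S\geq h(x+z_j)\geq\ell+|\zeta\cdot(y-x-z_j)|-2S\;.$$
The path thus stays in its slab, and $\tilde h(x+z_j)=h(x+z_j)$. By (\ref{straddle}) and (\ref{close}), $M\leq h(x)+S/16$. The same two inequalities at $x'$, with $h\leq\tilde h$, give $h(x')\leq M+S/16$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{half}]
We first find $\zeta_0$ with $q\pm\zeta_0\in K$, whose component orthogonal to $q$ has length at least $c\lambda(q)$. Split a vector realizing $\lambda(q)$ as $\zeta^\parallel+\zeta^\perp$, parallel and orthogonal to $q$, and put $D=1-\|q\|_*$. One of $q\pm\zeta^\parallel$ has dual norm $\|q\|_*+\|\zeta^\parallel\|_*$. So $\|\zeta^\parallel\|_*\leq D+\|\zeta^\perp\|_*$, and $\lambda(q)\leq C(D+|\zeta^\perp|)$. If $|\zeta^\perp|\geq D$, we take $\zeta_0=\zeta^\parallel+\zeta^\perp$. Otherwise we take a vector of dual norm $D$ orthogonal to $q$.

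Let $k_0=O(\log n)$ be such that $n^6\leq2^{k_0}S<2n^6$. Put $\zeta=\zeta_0/r$, and $q_j=q+j\zeta$ for $|j|\leq k_0+1$. Then $1/8\leq\|q_j\|_*\leq1-n^{-2}/2$. The area of the parallelogram spanned by $q_j$ and $\zeta$ does not depend on $j$, so the component of $\zeta$ orthogonal to $q_j$ has length at least $c\lambda(q)/r$. Lemma \ref{transfer} therefore applies to $(q_j,\zeta,2^kS)$ for $0\leq k\leq k_0$. We work on the event that its conclusions and those of Lemma \ref{rough} hold. Consider the assertion
$$\cL_k:\qquad T_n(x,y)\geq q_j\cdot(y-x)-2^kS\quad\text{for }|j|\leq k+1\text{ and }x,y\in\Lambda(n^{18}+kn^{11})\;.$$
By Lemma \ref{rough}(ii), $T_n(x,y)\geq q_j\cdot(y-x)$ whenever $|y-x|\geq n^5$. In particular, $\cL_{k_0}$ holds.

Suppose that $\cL_k$ holds and that $\cL_{k-1}$ fails at $(j,x,y)$. Write $S'=2^kS$ and $\ell=\lfloor q_j\cdot(y-x)\rfloor$. Then $1\leq\ell\leq n^6$ and $h_{q_j,\ell}(x)\leq\ell+1-S'/2$. Condition (\ref{conf}) is provided by $\cL_k$ at $j\pm1$. So $h_{q_j,\ell}\leq\ell-S'/4$ everywhere in $\Lambda(n^{19})$. Starting from the origin and concatenating five optimal paths, we reach $w\in\Lambda(n^9)$ with
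$$T_n(0,w)\leq5\ell-5S'/4\leq q_j\cdot w-5S'/4\;.$$
This contradicts $\cL_k$. By descending induction, $\cL_0$ holds, and it contains (a).

For (b), take $y$ from Lemma \ref{rough}(iii) with $p=q/\|q\|_*$. By (\ref{kesten}), $q\cdot y\geq cN$. Follow a $T_n$-geodesic from $0$ to $y$, and cut it each time the linear form $q$ has increased by at least $\ell$ since the previous cut. There are at least $(q\cdot y-\ell)/(\ell+C)$ complete pieces. One of them starts at some $x\in\Lambda(n^{16})$ and shows that
$$h_{q,\ell}(x)\leq(\ell+C)\,\frac{p\cdot y+r^3\sqrt N}{q\cdot y-\ell}\leq\frac{\ell}{\|q\|_*}+C\leq\ell+\frac{3S}4\;.$$
By $\cL_0$ and Lemma \ref{transfer}, $h_{q,\ell}\leq\ell+S$ throughout $\Lambda(n^{19})$.
\end{proof}

\section{Application to point-to-point passage times}\label{sec:app}

Proposition \ref{half} is most useful for slopes $q$ which nearly support the direction of travel, and which are midpoints of long chords of $K$. This leads to the following definition.

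\begin{defi}\label{def}
{\rm For $v\in\RR^d$, let
$$\sigma(v)=\inf_{q\in K}\Big(g_q(v)+\frac1{\lambda(q)}\Big)\;.$$
A point $u\in\partial\cB$ is \emph{curved in a section} if there is a two-dimensional linear subspace $P\ni u$ such that $\cB\cap P$ lies in a disc of $P$ whose boundary passes through $u$.}
\end{defi}

Since $K$ is bounded and $\lambda((1-t)p_v)\geq ct$, we always have $c\leq\sigma(v)\leq C|v|^{1/2}$ for $|v|\geq1$. The next lemma gives many directions in which $\sigma$ is much smaller.

\begin{lemm}\label{geom}
\begin{description}
\item[(i)] If $u$ is curved in a section and $v\to\infty$ at bounded distance from $\RR_+u$, then $\sigma(v)=O(|v|^{1/3})$.
\item[(ii)] If $u_0,u_1\in\partial\cB$ are linearly independent and $[u_0,u_1]\not\subset\partial\cB$, then some positive combination of $u_0$ and $u_1$ is a point of $\partial\cB$ curved in a section.
\item[(iii)] The points curved in a section form a set of Hausdorff dimension at least $d-2$. Its closure contains every point of $\partial\cB$ near which $\mu$ is not linear.
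\end{description}
\end{lemm}

\begin{proof}
Let $H$ be the support function of $\cB\cap P$, defined on $P$. By the Hahn--Banach theorem, $\{H\leq1\}$ is the orthogonal projection of $K$ on $P$.

For (i), let $p\in P$ be the outer normal to the disc at $u$, scaled so that $p\cdot u=1$, and let $\xi\in P$ be a unit vector orthogonal to $u$. The support function of the disc dominates $H$. It is smooth near $p$, where it has value $1$ and gradient $u$. Hence, for small $t>0$,
\begin{equation}\label{quad}
H(p\pm t\xi)\leq1+Ct^2\;.
\end{equation}
So the two points $(p\pm t\xi)/(1+Ct^2)$ are projections of points of $K$. The midpoint $q$ of the latter satisfies $\lambda(q)\geq t/2$ and $q\cdot u\geq1-Ct^2$. Thus $\sigma(v)\leq C(|v|t^2+1/t)$, and we take $t=|v|^{-1/3}$.

For (ii), let $P$ be spanned by $u_0$ and $u_1$. The linear form equal to $1$ at both points exceeds $1$ somewhere on the arc of $\partial\cB\cap P$ between them. By convexity, it is at most $1$ on the rest of $\partial\cB\cap P$. So, for an open set of unit vectors $\eta_0\in P$, the maximum of $\eta_0$ over $\cB\cap P$ is attained inside this arc. The convex function $H$ is twice differentiable almost everywhere, and we choose $\eta_0$ to be such a point. With $u=\nabla H(\eta_0)$, there is $R$ such that, for all unit vectors $\eta\in P$,
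$$H(\eta)\leq u\cdot\eta+\tfrac R2|\eta-\eta_0|^2=(u-R\eta_0)\cdot\eta+R\;.$$
This says that $\cB\cap P$ lies in the disc with centre $u-R\eta_0$ and radius $R$.

By (ii), $\mu$ is linear on any open convex cone containing no point curved in a section. Also by (ii), every plane through the last coordinate axis contains such a point off this axis, together with its opposite. Dropping the last coordinate and normalizing therefore maps these points onto the unit sphere of $\RR^{d-1}$. This map is locally Lipschitz, and (iii) follows.
\end{proof}

\begin{rem}
If (\ref{quad}) holds with $t^\beta$ in place of $t^2$, the same proof gives $\sigma(v)=O(|v|^{1/(1+\beta)})$. Any $\beta>1$ thus yields a power saving in the theorem below.
\end{rem}

Here is our main result. Recall that $Y$ is the minimum of $2d$ independent edge times.

\begin{theo}\label{main}
Let $d\geq2$, and let $\nu$ be any law on $[0,\infty]$ satisfying (\ref{hyp}). For all $v\in\ZZ^d$ with $|v|\geq2$,
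$$\|f_v^*-\mu(v)\|_2\leq C\sigma(v)\log^{62}|v|\;.$$
In particular, if $u$ is curved in a section and $v\to\infty$ at bounded distance from $\RR_+u$, then
$$\Var(f^*_v)=O\big(|v|^{2/3}\log^{124}|v|\big)\;,\qquad\EE f^*_v-\mu(v)=O\big(|v|^{1/3}\log^{62}|v|\big)\;.$$
If $\nu(\{\infty\})=0$ and $\EE Y^2<\infty$, the same statements hold for $f_v$.
\end{theo}

The last assertion rests on the following lemma, a variant of an estimate of Cox and Durrett \cite{CD}.

\begin{lemm}\label{moment}
If $\nu(\{\infty\})=0$, $\EE Y^2<\infty$ and $b$ is large enough, then $\EE\,T(0,0^*)^2<\infty$.
\end{lemm}

\begin{proof}
Put $\eps=\nu((b,\infty))$. Suppose that $0\notin\cC$, and let $A$ be the component of $0$ in $\ZZ^d\setminus\cC$. It is finite by (P1). Its edge boundary $\partial A$ is a minimal cutset between $0$ and infinity, all of whose times exceed $b$, and $|A|\leq|\partial A|^2$. Let $Z$ be the infimum of the $t\geq b$ such that some infinite self-avoiding path from $0$ has all its times at most $t$. If $Z>t\geq b$, some minimal cutset has all its times above $t$. A minimal cutset has at least $2d$ edges, and there are at most $C^m$ of them with $m$ edges, where $C$ depends only on $d$. If $\eps$ is small, then $\PP(|\partial A|=k)\leq2^{-k}$ and, for $t\geq b$,
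$$\PP(Z>t,\ |\partial A|=k)\leq\sum_{m\geq2d}C^{m+k}\,\nu((t,\infty))^{2d}\,\eps^{\max(m,k)-2d}\leq C2^{-k}\,\PP(Y>t)\;.$$
Hence $|A|Z$ is square integrable. Following such infinite paths until they leave $A$, we find a vertex $x\in\cC$ with $|x|\leq|A|$ and $T(0,x)\leq|A|Z$. Finally, $T(x,0^*)$ has moments of all orders, by (P1) and (P2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $n=\lceil|v|\rceil$ is large. Write $\sigma=\sigma(v)$. We shall prove that w.o.p.
\begin{equation}\label{target}
|T_n(0,v)-\mu(v)|\leq r^{31}\sigma\;.
\end{equation}
Together with Lemma \ref{rough}(i) and $\|f_v^*\|_4\leq Cn$, this gives the first assertion. The others then follow from Lemma \ref{geom}(i), Lemma \ref{moment} and the inequality $|f_v-f_v^*|\leq T(0,0^*)+T(v,v^*)$.

Take a nearly optimal slope in the definition of $\sigma$, and multiply it by $1-1/n$. This gives $p\in K$ with
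$$\|p\|_*\leq1-1/n\;,\qquad g_p(v)\leq C\sigma\;,\qquad\lambda(p)\geq1/(4\sigma)\;.$$
Set $S=r^{24}\sigma$, $s=rS$ and $\eps=r^{-3}$. A slope $q\in(1-\eps/2)K+(\eps/2)p$ satisfies $\lambda(q)\geq\eps\lambda(p)/2$ and $\|q\|_*\leq1-n^{-2}$. Proposition \ref{half} therefore applies to it, with this value of $S$, as soon as $\|q\|_*\geq1/4$. Applying it to $p$ itself gives the lower bound in (\ref{target}):
$$T_n(0,v)\geq p\cdot v-S\geq\mu(v)-2S\;.$$

For the upper bound, we build a path to $v$ out of optimal paths to half-spaces. We cannot choose where these paths end, so each new normal must correct the errors made so far.

\emph{A potential.} Define
$$\Psi(w)=s\log\Big(\frac1{\mathrm{vol}(K)}\int_Ke^{\eta\cdot w/s}\,d\eta\Big)\;,\qquad q_w=\nabla\Psi(w)\;.$$
Thus $q_w\in K$ is the mean of the probability measure $\pi_w$ on $K$ with density proportional to $e^{\eta\cdot w/s}$. Since $K$ is symmetric, $0\leq\Psi\leq\mu$. Since $\Psi$ is convex and $\Psi(0)=0$, we have $q_w\cdot w\geq\Psi(w)$. Restricting the integral to $(1-n^{-2})p_w+n^{-2}K$, we obtain
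\begin{equation}\label{psi}
g_{q_w}(w)\leq\mu(w)-\Psi(w)\leq rs\qquad\text{for }|w|\leq n^2\;.
\end{equation}
We claim that, for all $w$ and $\Delta$,
\begin{equation}\label{descent}
g_{q_w}(\Delta)\leq5S\quad\Longrightarrow\quad\Psi(w-\Delta)\leq\Psi(w)-\mu(\Delta)+2s\;.
\end{equation}
Indeed, under $\pi_w$ the variable $X=(\eta-q_w)\cdot\Delta/s$ is centred, log-concave and at most $5/r$. So $\EE|X|\leq10/r$. By Borell's lemma \cite{Borell}, a log-concave variable satisfies $\EE\exp(|X|/(C\,\EE|X|))\leq2$ for an absolute constant $C$. Hence $\EE e^{-X}\leq2$, and (\ref{descent}) follows from the identity
$$\Psi(w-\Delta)=\Psi(w)-q_w\cdot\Delta+s\log\EE e^{-X}\;.$$

\emph{One step.} Let $\hat q_w=(1-\eps)q_w+\eps p$. We work on the event that the conclusions of Proposition \ref{half} hold for all the slopes
$$\hat q_w\quad\text{and}\quad(\hat q_w+p_\Delta)/2\;,\qquad w,\Delta\in\Lambda(n^2)\;,$$
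whose dual norm is at least $1/4$. There are polynomially many of them, so this event holds w.o.p. Suppose that we are at $x\in\Lambda(Cn)$, and that $w=v-x$ satisfies
\begin{equation}\label{running}
\mu(w)\geq r^3s\;,\qquad g_p(w)\leq4r^3s\;.
\end{equation}
By (\ref{psi}), $g_{\hat q_w}(w)\leq2rs=2r^2S$. Hence $\|\hat q_w\|_*\geq1-2r^2S/\mu(w)\geq1/2$, and part (b) of Proposition \ref{half} applies with $\ell=\lfloor\mu(w)/(8r^2)\rfloor$. It provides $\Delta\in\Lambda(n^2)$ such that
\begin{equation}\label{move}
\mu(\Delta)\geq\hat q_w\cdot\Delta\geq\ell\;,\qquad T_n(x,x+\Delta)\leq\ell+S\;.
\end{equation}
The slope $(\hat q_w+p_\Delta)/2$ has dual norm at least $1/2$, as one sees by pairing it with $\Delta$. Part (a) for this slope gives
$$T_n(x,x+\Delta)\geq\hat q_w\cdot\Delta+\tfrac12g_{\hat q_w}(\Delta)-S\;.$$
Comparing with (\ref{move}), we get $(1-\eps)g_{q_w}(\Delta)\leq g_{\hat q_w}(\Delta)\leq4S$. So (\ref{descent}) applies, and
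\begin{equation}\label{progress}
\Psi(w-\Delta)\leq\Psi(w)-\mu(\Delta)+2s\leq\Big(1-\frac1{10r^2}\Big)\Psi(w)\;.
\end{equation}

\emph{Iteration.} Start from $x_0=0$. As long as $w_k=v-x_k$ has $\mu(w_k)\geq r^3s$, let $x_{k+1}=x_k+\Delta_k$, with $\Delta_k$ given by the step above. We must check that this step remains available. After $k\leq r^3$ steps, (\ref{progress}) gives
\begin{equation}\label{budget}
\Psi(w_k)+\sum_{i<k}\mu(\Delta_i)\leq\mu(v)+2r^3s\;.
\end{equation}
Thus $x_k\in\Lambda(Cn)$. By (\ref{psi}), $\mu(w_k)+\mu(x_k)\leq\mu(v)+3r^3s$, so that $g_p(w_k)\leq g_p(v)+3r^3s\leq4r^3s$. This is the second condition in (\ref{running}).

While the procedure runs, $\Psi(w_k)\geq1$ by (\ref{psi}). By (\ref{progress}), it therefore stops after $k\leq Cr^2\log n\leq r^3$ steps. We then join $x_k$ to $v$ by a shortest lattice path, at a cost of at most $Cr^2\cdot r^3s$. By (\ref{move}) and (\ref{budget}),
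$$T_n(0,v)\leq\sum_{i<k}\big(\mu(\Delta_i)+S\big)+Cr^5s\leq\mu(v)+r^6s\;.$$
Since $r^6s=r^{31}\sigma$, this establishes (\ref{target}).
\end{proof}

\end{document}
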